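# The Borovik–Cherlin conjecture holds in large rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *permutation group* (G,X) will mean a connected group G of finite Morley rank acting definably, faithfully and transitively on a set X of rank n ≥ 1. It is *generically t-transitive* if G has an orbit of rank tn on X^t.

**Conjecture** (Borovik–Cherlin [BC, Problem 9]). If (G,X) is generically (n+2)-transitive, then it is equivalent to (PGL_{n+1}(𝕂), ℙⁿ(𝕂)) for an algebraically closed field 𝕂.

**Previous results.** Borovik and Cherlin bounded t by some function of n. The conjecture was known in the following cases.

- It holds for n = 1 (Hrushovski) and n = 2 (Altınel–Wiscons [AW1]). Further results in [AW2] need extra hypotheses on the stabilizers.
- It holds for primitive groups of affine type (Berkman–Borovik [BB]).
- It holds for actions definable in ACF₀ (Freitag–Moosa [FM]), in DCF₀ (Freitag–Jimenez–Moosa [FJM]), and in ACF (Karhumäki–Ramsey [KR], September 2026).

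Karhumäki and Ramsey also deduce it from the open Cherlin–Zilber conjecture. The following results are unconditional.

**Theorem A.** *If (G,X) is generically t-transitive with t ≥ max(n+2, 10⁴), then it is equivalent to (PGL_{n+1}(𝕂), ℙⁿ(𝕂)). In particular, the Borovik–Cherlin conjecture holds for every n ≥ 9998.*

**Theorem B.** *For every n, generic t-transitivity implies t < 12n. If (G,X) is definably primitive, then rk G < 13n².*

I know of no earlier linear bound on t. The exact conjecture for 3 ≤ n < 9998 is not settled here.

**Method.** Our final identification step follows that of Burdges [Bu]. He restricts to a part of the 2-local structure on which the cores O(·) behave well. Either these cores generate a subgroup with a large normalizer, or the group is identified from root SL₂-subgroups, reflections on a 2-torus, and the Curtis–Tits theorem.

Our proof ends in a similar dichotomy, with point stabilizers in place of centralizers of involutions. Burdges assumes that proper simple sections are algebraic, which we cannot do. We work with *isolated* 2-elements, for which a Brauer–Wielandt rank formula holds unconditionally.

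The action of symmetric groups on the 2-tori of stabilizers comes from [BC], and the use of small Alt(m)-modules from [CDW, AW2]. The square-root technique of Lemma 3 is familiar from [BBC]. Lemmas 5 and 6 adapt finite group arguments in the style of Alperin, Glauberman and Feit–Tits.

## 2. Conventions and quoted results

Groups and actions are definable, apart from 2-subgroups and their normalizers. We write d(·) for definable hull, and O(H) for the largest connected normal subgroup of H without involutions. *Finite 2-rank* means that there is no infinite elementary abelian 2-subgroup. "Sylow" means Sylow 2-subgroup. We use the basic theory in [BN] and the following facts.

**(F1)** [BN, ABC] Sylow subgroups are conjugate, locally finite, and satisfy the normalizer condition. They meet normal subgroups in Sylow subgroups and map onto Sylow subgroups of quotients. Each is a finite extension of a central product of a connected group of bounded exponent and a 2-torus. A definable group normalizing a 2-torus induces a finite group on it.

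**(F2)** [AB, BuC] Let H be connected of finite 2-rank. Centralizers of 2-tori of H are connected, and every 2-element lies in a 2-torus. A maximal 2-torus T contains every 2-element of C_H(T). We put W(H) = N_H(T)/C_H(T).

**(F3)** (Hrushovski, [BN, 11.98]) A permutation group on a set of rank 1 is regular abelian, AGL₁(𝕂) or PGL₂(𝕂), where rk 𝕂 = 1.

**(F4)** An infinite simple group of rank at most 3, or of rank at most 5 with an involution, is PGL₂ [Fr, Wi, DW]. A simple group of infinite 2-rank is algebraic in characteristic 2 [ABC]. Definable groups of automorphisms of simple algebraic groups are inner-by-graph [BN, 8.4], and perfect central extensions of these algebraic groups are algebraic [AC].

**(F5)** ([BC]; see [AW1, §4]) In a faithful transitive action on a set of degree 1, only the identity fixes a generic subset. Generic t-transitivity passes to infinite quotients and to transitive finite covers. If t ≥ 2, there is an infinite definably primitive quotient. If (G,X) has no quotient of rank strictly between 0 and n, and t is its exact degree of generic transitivity, then rk G ≤ tn + n(n−1)/2.

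**(F6)** The conjecture holds for n = 2 [AW1] and for algebraic actions [KR]. A definably primitive group with a nontrivial abelian normal subgroup has t ≤ n+1 [BB].

**(F7)** (Curtis–Tits, [Ti]) Suppose a group is generated by subgroups L₁,…,L_n ≅ (P)SL₂(𝕂), n ≥ 3, each with a chosen pair of opposite root groups. Suppose that nonadjacent L_i commute, and that adjacent ones, with these root groups, are the fundamental root SL₂-subgroups of a group of type A₂. Then the group modulo its centre is PGL_{n+1}(𝕂).

**(F8)** For m ≥ 10, the only nontrivial irreducible Alt(m)-module of dimension less than m is the fully deleted permutation module [KL, 5.3.5]. Its dimension is m−2 if the characteristic divides m, and m−1 otherwise. Alternating groups have Schur indices 1. The finite irreducible reflection groups over ℚ₂ are the Weyl groups and one further group of rank 3 [CE].

## 3. Two-tori

Let T be a maximal 2-torus of H. Let λ(H) count the factors that contain an involution in a composition series of d(T) by connected subgroups. This number is monotone in H and additive in extensions.

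A 2-torus T is *closed* if it is maximal in d(T), and then λ(T) means λ(d(T)). A connected group H with λ(H) = rk H is a *full torus*. Such a group equals d(T), and its connected sections are full tori. An example is 𝕂* when rk 𝕂 = 1 and char 𝕂 ≠ 2.

The *Tate module* of T is Hom(ℤ(2^∞),T)⊗ℚ₂. A *reflection* is an involution whose −1-eigenspace on it has dimension 1.

**Lemma 1.**

(a) If B ≤ H, every orbit of d(T) on H/B has rank at least λ(H)−λ(B).

(b) A permutation group (H,Δ) satisfies λ(H) ≤ rk Δ.

(c) A finite 2-group acting definably and faithfully on a closed 2-torus T ≠ 1 has sectional rank at most 3λ(T)−1.

(d) If a finite 2-group P contains D₈^s, and P₀ ⊲ P is abelian, then P/P₀ has sectional rank at least s.

*Proof.* (a) Each point stabilizer in d(T) has λ ≤ λ(B).

(b) By (F5), some point is fixed by none of the finitely many involutions of T. Its stabilizer in d(T) has λ = 0.

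(c) A 2-group with no normal four-subgroup is metacyclic. Otherwise a normal four-subgroup splits T, up to isogeny, into at least two nontrivial eigentori. Its centralizer has index at most 2 and preserves each of them. Apply induction.

(d) The image of P₀∩D₈^s in (D₈/Z(D₈))^s is isotropic for the sum of the commutator forms, so it has dimension at most s. ∎

**Lemma 2.** Let H be connected of finite 2-rank. Every involution w ∈ W(H) is a product of reflections of W(H) that centralize C_T(w)°.

*Proof.* Put T₀ = C_T(w)° and L = C_H(T₀)/d(T₀), so that w acts as −1 in W(L). If W(L) has another involution w′, apply induction to w′ and w′w, whose fixed tori are larger. It remains to prove that if −1 is the only involution of W(L), then L has Prüfer 2-rank 1.

Take a counterexample L of least Morley rank, with maximal 2-torus T. Factoring out the centre, we may assume Z(L) = 1. Let v be a 2-element inverting T. By (F2), v² ∈ Ω₁(T).

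We find an involution z ∈ T centralizing a maximal 2-torus T′ that contains v. If v² ≠ 1, take z = v². Otherwise Ω₁(T) normalizes a maximal 2-torus T′ of C_L(v), and v ∈ T′ by (F2). Since Ω₁(T) is noncyclic and W(L) has only one involution, a suitable z exists.

Now C_L°(z) contains T and v, so it is a smaller counterexample. ∎

## 4. Isolated elements

Let u be a 2-element normalizing a connected group H. Call u *H-isolated* if u^h = u whenever h ∈ H and ⟨u,u^h⟩ is a 2-group. We record some elementary properties.

- By the normalizer condition, it suffices to test conjugates that commute with u.
- Isolation passes to invariant subgroups and, by (F1), to quotients.
- If u² centralizes H, then u inverts every [u,h]. Hence the automorphism induced by an isolated u is again isolated.
- An isolated element centralizes every 2-subgroup of H that it normalizes.

The last property shows that *an isolated element centralizes every invariant section that is a product of groups PGL₂ in characteristic ≠ 2.* Indeed, it centralizes a Sylow subgroup, so it normalizes each factor and acts on it as an inner automorphism. Every nontrivial 2-element of PGL₂ is noncentral in some Sylow subgroup, so this automorphism is trivial.

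**Lemma 3.** Let i be an H-isolated involution and Σ = i^H.

(a) [H,i] is transitive on Σ. If B ≤ H is connected and i-invariant, and rk i^B = rk Σ, then [H,i] ≤ B.

(b) If an involution j normalizes H and commutes with i, then rk Σ = rk i^{C_H(j)} + rk i^{C_H(ij)}.

*Proof.* Let x,y ∈ Σ. If d(xy) contained an involution z, then xz would be conjugate to x or y under d(xy), contradicting isolation. So d(xy) is uniquely 2-divisible.

It follows that exactly one c ∈ Σ satisfies x^c = y, namely the *midpoint* c = x(xy)^{1/2}. The elements x, y, c are conjugate under d(xy). This gives transitivity in (a).

If i^B is generic in Σ, it meets (i^B)^c for every c ∈ Σ. So c is a midpoint of two points of i^B, and Σ = i^B. This proves (a).

For (b), uniqueness of square roots shows that the fixed set of j in Σ is i^{C_H(j)}, and similarly for ij. Send x to the midpoint of x and x^j. This is a definable C_H(j)-equivariant map onto the fixed set of j. Its fibre over i is the fixed set of ij. ∎

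Let E be a finite elementary abelian group of H-isolated elements. For a nontrivial character χ of E put

H_χ = C_H°(ker χ), K_χ = [H_χ,E], w(χ) = rk H_χ − rk C_H(E).

Call χ a *weight* of H, of multiplicity w(χ), if w(χ) > 0. Then:

(1) rk C_H(B) = rk C_H(E) + Σ_{χ(B)=1} w(χ) for every B ≤ E.

(2) [H,i] = ⟨K_χ : χ(i) = −1⟩ for every i ∈ E.

(3) If χ ≠ ψ and χψ is not a weight, then [K_χ,K_ψ] = 1.

For B of index 4, formula (1) is Lemma 3(b) in C_H°(B). That four-group relation holds for every four-group section of E, so it determines rk C_H(B) from larger subgroups. Induction gives (1).

By (1), the right side of (2) has a generic orbit on i^H, so Lemma 3(a) gives (2).

For (3), put C = C_H°(ker χ ∩ ker ψ) and take i,j ∈ E dual to χ,ψ. Lemma 3 shows that j centralizes the normal subgroup [C,i]. Hence [C,j] centralizes it too.

**Dimension functions.** A *dimension function* on a finite q-group is a conjugation-invariant, order-reversing function f from its subgroups to ℕ such that:

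- f(B) < f(1) for B ≠ 1;
- if C/B is elementary abelian, then f(B)−f(C) = Σ_M (f(M)−f(C)), summed over the maximal subgroups M of C containing B.

The *weights* of an elementary abelian subgroup C are its maximal subgroups M with f(M) > f(C). They intersect trivially, so

(4) the rank of C is at most f(1)−f(C).

Suppose that H is transitive on Δ, and that a finite group of H-isolated elements acts compatibly and faithfully on Δ, fixing a point x. Then

f(B) = rk C_H(B) − rk C_{H_x}(B)

is the rank of the C_H(B)-orbit of x. It is a dimension function, by (F5) and by (1) applied in centralizers. We call its weights the *weights on Δ*. Multiplicities add along invariant chains of connected subgroups, and a layer with trivial action contributes no weights.

We have two sources of isolated elements.

**Lemma 4.** Let H be connected of finite 2-rank, with maximal 2-torus T. If W(H) centralizes a subtorus T′ ≤ T, then every u ∈ T′ is H-isolated.

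*Proof.* The connected group C = C_H(T′) contains N_H(T), hence a Sylow subgroup of H. Suppose u^h commutes with u. Conjugating in C_H(u), and then in C using (F2), we may assume u^h ∈ T. Since N_H(T) controls fusion in T, we get u^h = u. ∎

**Lemma 5.** Let Γ have finite 2-rank, let H = Γ°, and let T be a maximal 2-torus. Suppose Γ/H is perfect and Γ = HC_Γ(T). Then each Sylow subgroup R of Γ equals (R∩H)I, where I is strongly closed in R and consists of H-isolated elements.

*Proof.* Put S = R∩H. We may assume T = S°. By a Frattini argument, the normalizer of S in C_Γ(T) covers Γ/H. It centralizes T and, by (F2), S/T, so it induces an abelian group on S. As Γ/H is perfect, C = C_Γ(S) covers Γ/H.

After conjugation, R = SR₀ with R₀ Sylow in C. Put

I = ⟨u⁻¹u^c : c ∈ C and u, u^c ∈ R₀⟩, D = C_H(I) ≥ S.

The focal subgroup theorem in Γ/H gives R = SI. Call a 2-subgroup Q ≤ H *centric* if it contains all 2-elements of C_H(Q).

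*(i) If Q is centric, u ∈ C_Γ(Q), k ∈ C_H(Q) and [u,k] ∈ Z(Q), then [u,k] = 1.*

The map y ↦ [u,y] is a definable homomorphism from d(k) to a finite 2-group. It kills all 2-elements, so it is trivial by (F1).

*(ii) If h ∈ H and Q ≤ S∩S^h is centric, then h ∈ D·C_H(Q).*

Both Z(Q)R₀ and Z(Q)R₀^h are Sylow in C_H(Q)R₀. Multiplying h by an element of C_H(Q), assume they are equal. Then δ(u) = u⁻¹u^h is a homomorphism R₀ → Z(Q).

Let u,u^c ∈ R₀ with c ∈ C, and write c^h = ck with k ∈ C_H(Q). Then u^cδ(u^c) = (u^h)^{ck} = (u^c)^kδ(u). By (i), δ(u^c) = δ(u). Thus δ kills I.

*(iii) For every 2-subgroup Q ≤ D, the group D contains a Sylow subgroup of C_H(Q).*

Otherwise, Zorn's lemma and the chain condition on centralizers give a maximal counterexample Q. It is not Sylow in D, so a maximal 2-subgroup Q₁ of N_D(Q) is strictly larger. Statement (iii) for Q₁ shows that Q₁ is centric. Conjugating in D, assume Q₁ ≤ S.

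Choose a Q₁-invariant Sylow subgroup Q₂ of C_H(Q), and h ∈ H with Q₁Q₂ ≤ S^h. By (ii), a C_H(Q₁)-conjugate of Q₂ lies in D. This is a contradiction.

Now let u ∈ I commute with u^h. Let Q be Sylow in C_H(u,u^h). It contains the central 2-element u⁻¹u^h. Conjugating in C_H(u), and adjusting h by an element of C_H(u^h), we may assume Q ≤ S∩S^h.

By (iii), u centralizes a Sylow subgroup of C_H(Q). So does u^h ∈ uQ, and therefore Q is centric. Now (ii) and (i) give u^h = u.

Finally, suppose u ∈ I and u^g ∈ R. By Sylow conjugacy we can write g = ch with c ∈ C, h ∈ H and u^c ∈ R₀. Then u^c ∈ I, and isolation gives u^g = u^c. ∎

## 5. Reduction to finite 2-rank, and Theorem B

**Proposition.** Let (G,X) be definably primitive and generically t-transitive, with t ≥ n+2. Then either G has finite 2-rank, or (G,X) is (PGL_{n+1}, ℙⁿ).

*Proof.* We first show that *an infinite connected elementary abelian 2-group U cannot act faithfully on a connected group L of finite 2-rank.*

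In L⋊U, the group U is the connected bounded-exponent part of each Sylow subgroup containing it, and N_L(U) = C_L(U). Suppose u ∈ U commutes with u^h, where h ∈ L. Conjugating in C_L(u), assume that u^h centralizes U. Sylow conjugacy in C(u^h) gives c ∈ C_L(u^h) with U^{hc} = U. So u^h = u^{hc} = u.

Thus U consists of isolated elements. By (4), its finite subgroups have rank at most rk L, which is absurd.

By (F3) assume n ≥ 2, and suppose G has infinite 2-rank. By (F6) its socle is a product of infinite simple groups and has trivial centralizer. By the above and (F4), some factor L is algebraic over a field 𝕂 of characteristic 2, and G = L×C_G(L). If C_G(L) ≠ 1, both factors are regular and rk G = 2n < tn. So G = L.

Suppose a point stabilizer M is Zariski dense. Then every nontrivial normal subgroup of M° is dense, so the socle M₀ of M° is simple and dense. A maximal unipotent subgroup of G has rank at least (rk G)/3 > n, so it meets M in an infinite group. Hence M₀ has infinite 2-rank and is algebraic.

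By the Borel–Tits theorem on homomorphisms with dense image [BT], M₀ is the group of points of G over an algebraically closed subfield. The adjoint traces of M₀ form an infinite definable subset of that subfield. Such a subset generates 𝕂, so M₀ = G, a contradiction.

Thus M is closed, by maximality. The action is algebraic, of dimension at most n, and (F6) applies. ∎

**Proof of Theorem B.** Pass to a primitive quotient. By the Proposition we may assume that G has finite 2-rank. Since G involves Sym(t), which contains D₈^{⌊t/4⌋}, Lemma 1(b)–(d) and (F2) give ⌊t/4⌋ ≤ 3n−1. The bound on rk G follows from (F5). ∎

It also suffices to prove Theorem A for primitive groups. Indeed, suppose a primitive quotient is projective. It has rank n, so its kernel Z is finite and central. For z ∈ Z, some g maps a tuple (x₁,…,x_t) in the generic orbit to (x₁^z,x₂,…,x_t). This g fixes a projective frame, so it lies in Z. It also fixes x₂, so g = z = 1. Thus Z = 1, and since parabolic subgroups are connected, X = ℙⁿ.

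**From now on, all groups have finite 2-rank and m ≥ 9900.**

## 6. Minimal covers of alternating groups

An *m-cover* is a group A with a surjection π: A → Alt(m) such that no proper definable subgroup surjects. Every group mapping onto Alt(m) contains one.

An m-cover is perfect. Its proper definable subgroups have index at least m, and its proper definable normal subgroups lie in ker π. By Lemma 1(c):

(5) An m-cover centralizes every closed 2-torus with λ ≤ m/20 on which it acts.

**Lemma 6.** Let Q be a finite noncentral normal q-subgroup of an m-cover A. Suppose Q has an A-invariant dimension function with f(1) ≤ 2m. Then Q contains an elementary abelian normal subgroup of A with an orbit of at least m weights.

*Proof.* Take Q minimal noncentral. Since A is perfect, Q = [Q,A], and Q/(Q∩Z(A)) is a nontrivial irreducible 𝔽_qA-module. The q-th power map on Q/Q′ has central image, so it is trivial.

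If Q is abelian, A moves some weight, since otherwise it would centralize Q. That gives the required orbit.

Otherwise Q′ is central and elementary abelian. Choose a weight M of Q′. Commutation modulo M is a nondegenerate alternating form on the irreducible module, of dimension 2a say. In the preimage of a Lagrangian subspace, the elements with q-th power in M form a group C ≥ Q′. The quotient C/M is elementary abelian, and the image of C in the module has dimension at least a−1.

Since f(M) > f(Q′), some maximal subgroup M₁ of C contains M, does not contain Q′, and has f(M₁) > f(C). It has at least q^{a−1} conjugates under Q. Hence

(6) q^{a−1} ≤ f(1).

But GL_{2a}(q) involves Alt(m). So a ≥ 2 and m!/2 ≤ q^{4a²} ≤ (2m)^{16 log₂(2m)}, which is false. ∎

The double cover 2·Alt(m) contains an extraspecial 2-group with a = ⌊m/4⌋. The proof of (6) therefore rules out faithful actions of it in dimension at most 2m.

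**Lemma 7.** Let an m-cover A act through a nontrivial finite group on a connected abelian group V of rank less than m. Suppose V is A-minimal, meaning that it has no proper nontrivial connected invariant subgroup. Then ker π acts trivially, rk V ∈ {m−2, m−1}, and rk [V,Alt(m−1)] = m−2. If rk V = m−2, then V is also Alt(m−1)-minimal.

*Proof.* Assume A is finite and faithful. Then ker π is its Frattini subgroup, so it is nilpotent. The group V is divisible or has prime exponent p, and in the latter case O_p(A) = 1. For every other prime q, rk C_V(·) is a dimension function on q-subgroups. Lemma 6 makes ker π central, and the remark above makes it trivial.

By minimality, the ring generated by A in End V is prime. After tensoring with ℚ in the divisible case, it is a d×d matrix algebra over a field, by (F8). Matrix units show that d divides rk V. So the representation is the fully deleted one and d = rk V. The remaining assertions are properties of that module. ∎

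Call a closed 2-torus with an Alt(m)-action *standard* if λ = m−1 and its Tate module is the deleted permutation module.

**Lemma 8.** Let G be connected with λ(G) ≤ m+21. Let an m-cover A ≤ G act nontrivially on a closed 2-torus T ≤ G. Then A induces Alt(m) on T, and [T,A] is standard.

If λ(G) ≤ m, the Tate module of a maximal 2-torus containing T has a W(G)-invariant subspace Y containing that of [T,A], on which W(G) acts within one of these groups:

- ±Sym(m), with dim Y = m−1;
- ±Sym(m+1), with dim Y = m;
- {±1} wr Sym(m), with dim Y = m.

*Proof.* By a Frattini argument in C_G(T), some m-cover Ā ≤ W(G) induces the same group on T as A does. The roots of the reflections of W(G) span a space of dimension at most λ(G). By Lemma 2, Ā acts nontrivially on it.

If Ā moves an irreducible component, it has an orbit of at least m components, all of rank 1. Let Y be their sum. Otherwise, by (F8), it acts nontrivially on a component Y of type A_r with r ≥ m−1, or B_r or D_r with r ≥ m. The normalizers of these reflection groups give the last assertion.

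In every case Ā acts on Y by signed permutations of at most m+22 coordinates. It acts trivially modulo Y, by (5). It has one nontrivial orbit on the coordinates, of size m.

So ker π consists of sign changes, and it has order at most 2 or is the group of all even sign changes. In the second case Ā splits, contrary to minimality. The double cover was excluded above. Thus Ā = Alt(m), acting on these m coordinates by its permutation representation. ∎

## 7. Block systems

Let an m-cover A act on a connected group H, and put s = ⌊m/32⌋. A *block system* is a subgroup

E = E₁×⋯×E_s ≤ HA, with each E_b ≅ (𝔽₃₂,+),

consisting of H-isolated elements, on which N_{HA}(E) induces at least 𝔽₃₂* wr Sym(s).

The *support* of a character is the set of blocks on which it is nontrivial. The 31^r·C(s,r) characters with support of size r are conjugate. Hence, if rk H < 0.9m², every weight has support of size 1 or 2, and those of size 2 have multiplicity 1.

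A standard torus of isolated elements contains a block system if its Alt(m)-action is induced by HA. To see this, take 31-cycles σ_b in s disjoint sets of 32 letters. Let E₁ be an irreducible σ₁-submodule of Ω₁([T,σ₁]), and transport it to the other sets.

**Lemma 9.** Suppose rk H < 0.9m² and E is a block system. Let V₀ be a minimal infinite connected normal subgroup of H. If C = C_H(V₀) is A-invariant and rk C ≤ m, then [H,E] ≤ C.

*Proof.* We begin with a claim. *Let χ₁,χ₂,χ₃ be weights with product 1 whose supports are the three pairs from three blocks. Then the groups K_a = K_{χ_a} commute.* Note that N(E) permutes these weights cyclically.

Put L = C_H°(ker χ₁∩ker χ₂), L₀ = C_H°(E), and N = [L,E] = ⟨K₁,K₂,K₃⟩. Then L = NL₀ and rk L = rk L₀+3.

Choose i_a ∈ E with χ_a(i_a) = −1. Its class Σ_a under H_{χ_a} has rank 1. The group induced on Σ_a is not PGL₂, since i_a would then centralize it and fix Σ_a pointwise. So, by (F3), L₀ induces at most 𝕂* on each Σ_a. The kernel L₁ of L₀ on all three classes centralizes N and is normal in L. The quotient L₀/L₁ is a full torus of rank at most 3.

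If that rank is 3, some 2-torus of L₀ acts trivially on Σ₂ and Σ₃ but not on Σ₁. Its centralizer in L contains K₂ and K₃ and lacks the weight χ₁. So (3) proves the claim.

Otherwise L̄ = L/L₁ has rank at most 5. Let R be its connected solvable radical, and suppose R has no weights. Then R ≤ L₀/L₁, so L̄/R has rank 3 or contains an involution. By (F4) it is (P)SL₂, which E centralizes. Hence the image of N = [N,E] lies in [R,E] = 1, which is absurd.

So R has all three weights, and N is solvable by Lemma 3(a). Similarly N′ has no weights, since otherwise N′ = N. Thus E centralizes N′, and so does N = [L,E].

Choose j ∈ E with χ₁(j) = −1 and χ₂(j) = 1. The group K₁ is generated by elements x inverted by j. For y ∈ K₂ we have [x,y] = [x,y]^j = [x,y]⁻¹. So [K₁,K₂] is connected of exponent at most 2, hence trivial. This proves the claim.

Put N_b = [H,E_b] ⊲ H. Each N_b contains or centralizes V₀. If one of them lies in C, then all do, by symmetry. So suppose they all contain V₀.

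Let χ be a weight with support of size 2, and choose a block b outside that support. If a weight ψ is nontrivial on E_b, then either χψ has support of size at least 3, or the claim applies to χ, ψ, χψ. By (2) and (3), K_χ centralizes N_b. So K_χ ≤ C, and χ is a weight of C°. This is impossible, because χ has more than m conjugates.

Therefore all weights have support of size 1. By (3), N₁ centralizes N₂ ≥ V₀. So N₁ ≤ C after all. ∎

A *step* for A is a pair B₀ < B₁ of connected A-invariant groups with no such group strictly between them.

**Lemma 10.** Let B₀ < B₁ be a step, with rk B₁ < 0.9m² and Δ = B₁/B₀ of rank at most m. Let H̄ and B̄ be the groups induced on Δ by B₁ and B₀.

(a) Suppose λ(B₁) ≤ m/20, and a block system E ≤ A with π(E) ≠ 1 acts nontrivially on Δ. Then H̄ = V⋊B̄, where V is abelian, A-minimal, without involutions, and of rank greater than m/2. The group B̄ is a full torus of rank at most 1, centralized by A.

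(b) Suppose λ(B₀) ≤ 1, and B₁ contains a standard torus T* of B₁-isolated elements. Suppose its normalizer in B₁A supplements B₁ and induces its Alt(m)-action. Then H̄ is abelian and rk Δ ≥ m−1.

*Proof.* Let V be a minimal infinite connected H̄A-invariant subgroup of H̄. In (b), T* acts on Δ with finite kernel, and we choose V inside the normal closure of the image of d(T*). Since we have a step, V is transitive on Δ.

Suppose V is nonabelian. The socle of L = H̄/C_{H̄}(V) is a product of simple groups, permuted transitively by A. Some block system acts nontrivially on this socle. In (a) we can take E, since V is transitive and E fixes a point. In (b) we take one in the image of T*.

By Lemma 9 the socle is not simple, so it has at least m factors. Consider the image in it of the connected point stabilizer in V. This image contains no simple factor. If it projected onto every factor, it would be a product of diagonals, of corank at least 3m/2. So all its projections are proper, and each has corank 1.

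By (F3), the factors are groups PGL₂. But isolated elements centralize their product. This contradiction shows that V is abelian. Hence V is regular and self-centralizing, and H̄ = V⋊B̄.

In (b), λ(V) > 0. By minimality V is the hull of a 2-torus, so it is central and H̄ = V.

In (a), choose a minimal infinite connected H̄-normal subgroup V₀ ≤ V. If its centralizer is A-invariant, that centralizer is V. Lemma 9 then shows that E, and therefore A, centralizes H̄/V.

Otherwise V₀ has at least m conjugates with distinct centralizers. They are pairwise nonisogenous as H̄-modules, so their ranks add and each has rank 1. By (F3), H̄/V is a full torus, and (5) applies. In both cases A centralizes B̄.

Since 31s > m/2, the weights of V have multiplicity 1. So B̄ normalizes a rank-one subgroup K_χ of V. It acts faithfully on it, because the A-conjugates of K_χ generate V. Now (F3) describes B̄.

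The group V is a sum of B̄-conjugates of an A-minimal subgroup. Each has rank at least 31s, so V is A-minimal. Finally, an involution in V would make V the hull of a 2-torus, contradicting (5). ∎

## 8. The chain of stabilizers

For the rest of the paper, (G,X) is definably primitive, and its exact degree of generic transitivity is t ≥ max(n+2,10⁴). Fix (x₁,…,x_t) in the generic orbit.

Let H_I be the connected pointwise stabilizer of the x_j with j ∉ I. It has rank rk H_∅+|I|n. It has a generic orbit on X^I, so it realizes every permutation of the x_i with i ∈ I. Comparing ranks gives ⟨H_I,H_J⟩ = H_{I∪J}.

For 0 ≤ k ≤ 23 put H_k = H_{{1,…,k}} and λ_k = λ(H_k). Choose nested maximal 2-tori T_k ≤ H_k. At *level k* we write m = t−k. Then

λ_k ≤ n ≤ m+21, and rk H_k < 0.9m² by (F5).

Choose A₀ ≥ A₁ ≥ ⋯, where A_k fixes x₁,…,x_k and is an m-cover through its action on the other points. For k ≥ 1, H_kA_k acts faithfully on H_k/H_{k−1}, which has rank n.

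Call level k *toral* if A_k is not contained in H_kC_G(T_k). At the first toral level, if there is one, Frattini arguments give an m-cover A* ≤ H_kA_k that centralizes T_{k−1} and acts nontrivially on T_k. (Put T₋₁ = 1.) Lemma 8 gives

(7) λ_k − λ_{k−1} ≥ t−k−1.

In particular, level 0 is not toral.

**Lemma 11.** Suppose level k ≥ 1 is not toral. Let A ≤ H_{k−1}A_k be an m-cover centralizing a closed 2-torus T′ ≤ H_k with λ_k−λ(T′) ≤ m/20. Then A contains an elementary abelian group E of H_k-isolated elements such that either

(i) E is a block system with π(E) ≠ 1, whose symmetries are induced by N_A(E); or

(ii) E ⊲ A, E ≤ ker π, and E has an orbit of at least m weights on H_k/H_{k−1}.

*Proof.* Let Ē ≤ Alt(m) be the product of the translation groups of s disjoint copies of 𝔽₃₂. Choose a Sylow subgroup P of A with π(P) ≥ Ē, and a Sylow subgroup R ≥ PT′ of H_kA. Take I from Lemma 5, and put J = P∩I and T = R°.

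Since C_R(T) = TI, we have C_P(T)′ ≤ J. The group P/C_P(T) acts faithfully on T/T′, so its sectional rank is at most 3m/20. But π(P) contains D₈^{⌊m/6⌋}. Lemma 1(d) therefore gives π(J) ≠ 1.

The group π(J) is strongly closed in π(P). Every involution of Alt(m) has a commuting conjugate whose product with it is a double transposition. Every involution is also a product of commuting double transpositions. Hence π(J) contains all involutions of π(P), and so contains Ē.

Put Q = J∩ker π. By strong closure, a Frattini argument and minimality of A, every finite characteristic subgroup of Q is normal in A. If one is noncentral, Lemma 6 gives (ii).

Otherwise Q° is central. Then Q is a union of finite characteristic subgroups, so Q is central too. Let J₀ be the preimage of Ē in J. By a Frattini argument, N_A(J₀) induces 𝔽₃₂* wr Sym(s) on Ē = J₀/Q.

The automorphisms of J₀ that are trivial on Q and Ē form a finite 2-group. So the base group (𝔽₃₂*)^s lifts to a group Θ of automorphisms of J₀, whose normalizer still induces the wreath product.

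Since −1 is not a power of 2 modulo 31, Ē has no nonzero Θ-invariant bilinear form. Hence J₀ is abelian, J₀ = Q×[J₀,Θ], and E = [J₀,Θ] satisfies (i). ∎

**Lemma 12.** If levels 1 and 2 are not toral, then λ₂ ≤ (t−2)/20.

*Proof.* If some level between 3 and 23 is toral, (7) gives λ₂ ≤ 22. Otherwise choose k in this range with λ_k−λ_{k−1} ≤ n/21 ≤ m/20. Since level k−1 is not toral, Lemma 11 applies with T′ = T_{k−1}.

For each weight χ on H_k/H_{k−1}, let Δ_χ be the orbit of the base point under C°_{H_k}(ker χ). In case (i) there is one orbit of weights, and rk Δ_χ = n−31s+1 ≤ m/32+53. In case (ii) there are at most 22 orbits, and each Δ_χ has rank at most 22.

Since A centralizes T′, the kernel of T′ on Δ_χ depends only on the orbit of χ. By Lemma 1(b), there is a closed subtorus T″ acting trivially on all the Δ_χ, with

λ(T′)−λ(T″) ≤ max(m/32+53, 484) ≤ (t−2)/20.

If a connected group has a 2-torus in the kernel of an action, a Frattini argument shows that the centralizer of that torus induces the same permutation group. So replacing H_k by C_{H_k}(T″) changes neither f(E) nor f(ker χ) for any weight χ.

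By (1), the orbit of the base point under C_{H_k}(T″) has rank n. As T″ fixes that orbit pointwise, T″ = 1. Since λ₂ ≤ λ(T′), the lemma follows. ∎

## 9. The nontoral case: the cores generate a normal subgroup

Suppose levels 1 and 2 are not toral. We derive a contradiction. Write P_j = H_{{j}} and H = H₂, so that P₁ = H₁. By Lemma 12, we may use Lemma 11 with T′ = 1 at both levels.

**Step 1: the action of A₁.** Since t−1 > n, the group A₁ contains a block system. It acts nontrivially on some step of any unrefinable A₁-invariant chain from H₀ to P₁. Lemma 10(a) describes that step as V⋊B̄.

The group A₁° ≤ H₀ acts on V through B̄, hence centrally. So the image of A₁ is perfect and centre-by-finite, and therefore finite. Lemma 7 now shows that ker π acts trivially on this step, that the step has rank at least t−3, and that

(8) rk([P₁,A₂]H₀/H₀) ≥ t−3.

Alternative (ii) of Lemma 11 cannot hold for A₂. Its noncentral group E would be P₁-isolated, so Lemma 6 would give a subgroup with at least t−2 weights on P₁/H₀. But E acts trivially on the step just found.

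So A₂ contains an H-isolated block system E with π(E) ≠ 1.

**Step 2: a quotient of rank one.** Choose a step B < H for A₂ with P₂ ≤ B. The action on H/B is generically 2-transitive. In the conclusion of Lemma 10(a) the point stabilizer is too small for this. So E, and hence A₂, acts trivially on H/B.

Let M be the kernel of H on H/B, and put N = [H,A₂] ≤ M. By (8),

n = t−2, rk(H/B) = 1, B = NP₂.

By (F3), H/M is PGL₂ or AGL₁.

**Step 3: H/M is not PGL₂.** Suppose it is. Then P₁ and P₂ map onto distinct Borel subgroups. By (8), H₀ maps onto their common torus. Since level 0 is not toral, some g ∈ C_G(T₀) induces (12)(34) on the points.

The group H has finitely many normal subgroups with quotient PGL₂. Its quotient by their intersection is a product of such groups. This product is centralized by E, and hence by A₂. So N ≤ M^g.

If M^g ≠ M, then M ≤ NP₂ covers H/M^g, and so does P₂. But the image of P₂ = P₁^g there is a Borel subgroup. Thus g normalizes M.

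By (F4), g induces an inner automorphism of H/M. It centralizes the 2-torsion of a maximal torus and interchanges the two Borel subgroups containing that torus. This is impossible.

**Step 4: P₂ < B is a step for A₂.** Now P₁ maps onto 𝕂* in H/M. Its quotient by the intersection of the A₁-conjugates of P₁∩M is a full torus. By (5), [P₁,A₁] ≤ M. Together with (8), this gives

B* := [P₁,A₁]H₀ = (P₁∩B)°, and rk(B*/H₀) = t−3.

Apply Step 1 to a chain through B*. It shows that H₀ < B* is a step for A₁, with rk V = t−3. By Lemma 7 it is also a step for A₂.

If B′ were connected and A₂-invariant with P₂ < B′ < B, then genericity of P₁P₂ would give H₀ < (P₁∩B′)° < B*. So no such B′ exists.

**Step 5: the cores.** The group E acts nontrivially on B/P₂, since it is faithful on H/P₂ and trivial on H/B. By Lemma 10(a) and faithfulness, M embeds in a finite power of a group V′⋊B̄′. Here V′ is abelian without involutions, and B̄′ is a full torus.

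Thus O(M) is abelian and normal in H, and M°/O(M) is a full torus. For j = 1,2, the quotient P_j/(P_j∩O(M))° is then a full torus, by additivity of λ. Consequently

O(P_j) = (P_j∩O(M))°.

By (5), [P₁,A₂] ≤ O(P₁). Since O(M) ≤ B, inequality (8) and a comparison of ranks give O(M) = O(P₁)O(P₂).

The points can be permuted arbitrarily by G. So for all j ≠ l, the product O(P_j)O(P_l) is an abelian group normalized by P_j and P_l. Hence ⟨O(P_j) : 1 ≤ j ≤ t⟩ is abelian, and it is normal in ⟨P₁,…,P_t⟩ = G.

By primitivity this subgroup is regular on X. But O(P₁) is nontrivial and fixes x₂. This is the required contradiction.

## 10. The toral case

We now know that the first toral level is k = 1 or 2. Put m = t−k, H = H_k and T = T_k. Let Ā ≅ Alt(m) be the group induced on T by A*, and let T* = [T,A*], a standard torus. We have n ≤ m and λ_{k−1} ≤ 1. Since the level is toral, W(H)∩Ā = 1.

**Lemma 13.** W(H) centralizes T*.

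*Proof.* Let Y₀ be the intersection of the Tate module of T with the space Y of Lemma 8. Then W(H)⋊Ā acts on Y₀ within one of the three groups listed there. The quotient torus corresponding to Y₀ has λ ≤ 1, so the kernel of the associated permutation action does not involve Alt(m).

The permutation image of W(H) is therefore normalized by Alt(m) and does not contain it. So that image is trivial, and W(H) acts on Y₀ by signs.

Suppose a 2-element w ∈ W(H) acts nontrivially on Y₀. If w² ≠ 1, some power of w is an involution trivial on Y₀. Lemma 2 then shows that Y₀ has codimension 1, which forces w² = 1. So w is an involution.

By Lemma 2, some reflection of W(H) acts nontrivially on Y₀. We are therefore in the monomial case: T has Prüfer rank m = n, we have k = 2, and W(H) contains all the sign changes ε₁,…,ε_m. The group H₁ has Prüfer rank at most 1, so by (F2) its sectional 2-rank is at most 2.

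For j = 0,3,6 put S_j = C_T(ε₁,…,ε_j)° and C_j = C_H(S_j). By Lemma 1(a), all orbits of C₀ ≤ C₃ ≤ C₆ on H/H₁ have rank n−1 or n. An orbit of C_{j+3} on which C_j is intransitive contains a C_j-orbit of smaller rank. Hence, for j = 0 or 3, C_j is transitive on some orbit of C_{j+3}.

A point stabilizer in C_{j+3} then induces ⟨ε_{j+1},ε_{j+2},ε_{j+3}⟩ on S_j. This gives H₁ sectional 2-rank at least 3, a contradiction. ∎

By Lemma 4, the elements of T* are H-isolated.

Let B ≤ H be connected and A_k-invariant, with maximal 2-torus T_B. Conjugating T, assume T_B ≤ T. By Frattini arguments in B and C_H(T_B), the common normalizer of T_B and T covers HA_k/H. So it induces Alt(m) on T*. By irreducibility, either λ(B) ≤ 1, or T* ≤ B and N_{BA_k}(T_B) induces Alt(m) on T*.

Lemma 10(b) therefore gives a step

H_{k−1} ≤ B₀ ⊲ B₁ ≤ H, with B₁/B₀ abelian of rank at least m−1.

### The case k = 2 is impossible

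Generic 2-transitivity rules out B₁ = H. So B₀ = H₁ and rk(H/B₁) = 1. The kernel of H on H/B₁ embeds in a finite power of B₁/B₀, so it is abelian. Let C be the hull of its maximal 2-torus. Then C is central in H, and λ(C) ≥ m−2 by Lemma 1(b).

For each c ∈ C, the pair (x₁^c,x₂) lies in the generic H-orbit. So a subgroup of the stabilizer of x₂ in H maps onto C. This gives λ₁ ≥ m−2, a contradiction.

### The case k = 1: identification

Now n = m−1 = t−2, H₀ = 1, and D = H₁ is a full torus of rank n. Its 2-torsion T = T* is a maximal 2-torus of G. Since D is abelian and has a generic orbit, C_G(T) = D.

Put J = {2,…,t}. The setwise stabilizer of {x_a : a ∈ J} normalizes D and induces Sym(J). By Lemmas 8 and 2, W(G) = Sym(J), and the transpositions are its reflections.

For I ⊆ J, put G_I = H_{{1}∪I} and T^I = C_T(Sym I)°. The Weyl group of G_I is Sym(I). So the elements of T^I are G_I-isolated, by Lemma 4.

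Let T′ ≤ T be closed of corank r. Then C_G(T′) permutes the d(T′)-orbits in its generic orbit on X, and these form a set of rank r. The kernel embeds in a finite power of d(T′). Its connected component is thus a central full torus, so it lies in D. Comparing ranks, that component is d(T′).

**Root subgroups.** Apply this to T^{ab}. Its centralizer has nontrivial Weyl group, so (F3) and (F4) give

C_G(T^{ab}) = d(T^{ab})L_{ab}, with L_{ab} ≅ (P)SL₂(𝕂).

The centralizer of T^{ab} in G_{ab} also has nontrivial Weyl group. Hence L_{ab} ≤ G_{ab}.

By (4), applied to Ω₁(T^{ab}), the L_{ab}-orbit of x_a has rank at most 1. It contains x_b, so it is a projective line. Let U_{ab} be the root group of L_{ab} fixing x_b. It lies in G_a and moves x_a.

The connected kernel of T on this line is T^{ab}. By Lemma 1(b), for a ∉ I:

(9) the orbit of x_a under ⟨D, U_{ab} : b ∈ I⟩ has rank at least |I|.

So D and the U_{ab} generate every G_a, and hence G. The tori of the L_{ab} generate D, and the L_{a,a+1} contain representatives for generators of W(G). Therefore the n groups L_{a,a+1} generate G.

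**Adjacent pairs.** By (9), C_G(T^{abc}) has rank at least n+6. So it induces a group of rank at least 8 on the associated set of rank 2.

This action has no quotient of rank 1. The kernel of D on such a quotient would give a Sym{a,b,c}-invariant subtorus strictly between T^{abc} and T. By (F5) the action is generically 4-transitive, and by (F6) the induced group is PGL₃.

Hence L_{ab} and L_{bc} are fundamental root SL₂-subgroups of a group of type A₂, relative to the torus given by D.

**Disjoint pairs.** Let a,b,c,d be distinct. Let B be the kernel of the action of T^{ac} on U_{ab}×U_{cd}. It has Prüfer rank n−3. Put C = C°_{G_{ac}}(B).

The four-group F = Ω₁(T^{ac}/B) acts on C by isolated automorphisms. It acts on U_{ab} and U_{cd} by independent characters χ and ψ. Conjugating by (ac), it acts on U_{cb} by χ and on U_{ad} by ψ.

Consider the chain D < (C∩G_a)° < C. Its layers correspond to the orbits of x_a and x_c. Each has rank at most 3, by (4) applied to Ω₁(B°).

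In the first layer, U_{ac} contributes fixed rank at least 1. By Lemma 3(a), U_{ab} and U_{ad} contribute the weights χ and ψ. The groups U_{ca}, U_{cb} and U_{cd} do the same in the second layer. This accounts for both layers, so χψ is not a weight of C.

By (3), [U_{ab},U_{cd}] = 1. As this holds for all distinct indices, [L_{ab},L_{cd}] = 1.

**Conclusion.** Since G is centreless, (F7) gives G ≅ PGL_{n+1}(𝕂). Under this isomorphism D = C_G(T) is a maximal torus, and the U_{ab} are its root groups.

The stabilizer of x₂ contains D and every U_{ab} with a ≠ 2. These generate the stabilizer of a point or a hyperplane of ℙⁿ(𝕂), which is a maximal subgroup. Applying duality if necessary, (G,X) is equivalent to (PGL_{n+1}(𝕂), ℙⁿ(𝕂)). This proves Theorem A. ∎
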